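\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{oquestion}[theorem]{Open question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Jac}{Jac}

\title[Lorentzian area and the Harris inequality]{Planar Ising ferromagnets: Lorentzian area and the Harris inequality $\alpha\le 0$}
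\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no planar Ising ferromagnet has a specific heat more singular than Onsager's logarithm. On any planar graph with $n$ vertices and non-negative couplings bounded in mean square, the specific heat is $O(\log n)$ at every temperature, and the internal energy is log-Lipschitz in the temperature, uniformly in $n$. For two-dimensional random-bond and diluted Ising models with disorder of any strength, this gives the inequality $\alpha\le0$ predicted by the Harris criterion. The proof bounds the area of a space-like cylinder in $\R^{2,2}$ that is attached to a pair of edges and glued from Lorentz-minimal quadrilaterals.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{General context and basic definitions}
Let $G=(V,E)$ be a finite simple planar graph with couplings $J_e\ge0$. For $\sigma\in\{\pm1\}^V$ and $e=uv$ write $\eps_e=\sigma_u\sigma_v$. The Ising model gives $\sigma$ the probability $\cZ_G(J)^{-1}\exp(\sum_eJ_e\eps_e)$. Its \emph{pressure} at inverse temperature $\beta$ is the convex function
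\[
\Pi_G(\beta)\ :=\ |V|^{-1}\log\cZ_G(\beta J).
\]
The internal energy per site is $-\Pi_G'$, and the \emph{specific heat} is $\beta^2\Pi_G''$. In the thermodynamic limit, the exponent $\alpha$ describes the singularity $|\beta-\beta_c|^{-\alpha}$ of the specific heat. On the homogeneous square lattice this singularity is a logarithm~\cite{Onsager}.

The argument of Harris~\cite{Harris} predicts that a positive $\alpha$ cannot survive independent disorder in the couplings, so that $\alpha\le0$ in a disordered ferromagnet. The planar Ising model is the marginal case of this criterion, and for it Dotsenko and Dotsenko~\cite{DD} predicted the singularity $\log\log|\beta-\beta_c|^{-1}$. Luck~\cite{Luck} extended the criterion to aperiodic structures.

Much less has been proved. Aizenman and Wehr~\cite{AW} showed that two-dimensional models with independent random bonds have no latent heat; see~\cite{DHP} for quantitative versions of their argument. Continuity of the energy, however, is compatible with every $\alpha<1$. Chayes, Chayes, Fisher and Spencer~\cite{CCFS} proved $\nu\ge2/d$ for a finite-size correlation length. This gives $\alpha\le0$ only if one assumes the hyperscaling relation $2-\alpha=d\nu$. A direct proof of the corresponding inequality is known for pinning models~\cite{GT}. For the planar Ising model, Gallone and Mastropietro~\cite{GM} treated weak quasi-periodic modulations. Convergence of interfaces to SLE has been obtained for disorder that vanishes with the mesh size~\cite{Mahfouf} and, very recently, for fixed and sufficiently weak two-valued disorder~\cite{OAI}. To our knowledge, the inequality $\alpha\le0$ has remained open for general random-bond and diluted models.

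We prove it here, and we find that in the plane it does not depend on randomness. It holds on every planar graph and for every choice of ferromagnetic couplings bounded in mean square.

\subsection{Energy correlations and Lorentzian area}
Consider the covariance matrix
\begin{equation}\label{eq:K}
K(e,f)\ :=\ \tanh(2J_e)\tanh(2J_f)\Cov(\eps_e,\eps_f).
\end{equation}
By Griffiths' second inequality its entries lie in $[0,1]$. All our results follow from one pointwise estimate.

\begin{theorem}\label{thm:bubble}
There is an absolute constant $C$ such that, for every finite simple planar graph, all couplings $J\ge0$ and all edges $e\ne f$,
\begin{equation}\label{eq:bubble}
\sum_{x\in E}K(e,x)K(x,f)\ \le\ C\,K(e,f)\log\frac{2}{K(e,f)}\,.
\end{equation}
The right-hand side is understood as $0$ if $K(e,f)=0$.
\end{theorem}

The idea behind the proof comes from the work of Chelkak, Laslier and Russkikh~\cite{CLR2} on perfect t-embeddings. They choose two solutions of the Kasteleyn equation on each bipartite class by a condition at the outer face, and thus realize a dimer graph as a space-like surface in $\R^{2,2}$. The conformal structure is then read from the Lorentz-minimal surface with the same boundary. For the underlying embeddings see~\cite{KLRR,CLR1}, and for their Ising counterparts see~\cite{Chelkak,Park}.

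We use these two ingredients without taking a scaling limit. Each edge of $G$ can serve as an outer face of degree four, and it then determines a two-dimensional space of fermionic observables. We take one space from $e$ and the other from $f$. Their products are $2\times2$ matrices of rank one, that is, light-like vectors in $\R^{2,2}=(\mathrm{Mat}_2(\R),\det)$. These vectors form a cylinder made of light-like quadrilaterals, one for each edge $x\ne e,f$, and we fill every quadrilateral with a Lorentz-minimal surface. Up to local weights, the area of the cylinder is the left-hand side of~\eqref{eq:bubble}, and its squared circumference is $K(e,f)$. Theorem~\ref{thm:bubble} thus bounds the modulus of the cylinder. The reason for the bound is that each unit of modulus forces a certain observable to decay, while the total decay is controlled by $K(e,f)$.

This description is only a guide. The proof below is self-contained and requires no non-degeneracy assumption on the surface.

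\subsection{Main result and organization of the paper}
Throughout, $C$ denotes absolute constants.

\begin{theorem}\label{thm:main}
Let $G$ be a finite simple planar graph with $n\ge2$ vertices and couplings $J\ge0$. Put $M:=n^{-1}\sum_eJ_e^2$.

\smallskip
\noindent {\rm(i)} For every non-empty $A\subset E$ and all real numbers $u_e$,
\[
\Var\Big(\sum_{e\in A}u_e\tanh(2J_e)\,\eps_e\Big)\ \le\ C\log(2|A|)\sum_{e\in A}u_e^2 .
\]
{\rm(ii)} For every $\beta>0$ we have $\beta^2\Pi_G''(\beta)\le C(1+\beta^2M)\log n$.

\smallskip
\noindent {\rm(iii)} For every $\beta>0$ and $0<\delta\le\min(\beta,\frac12)$,
\[
0\ \le\ \Pi_G'(\beta+\delta)-\Pi_G'(\beta)\ \le\ C(1+M+\beta^{-2})\,\delta\log(1/\delta).
\]
\end{theorem}

\begin{corollary}[Harris inequality]\label{cor:harris}
Let $(J_e)$ be a translation-invariant family of non-negative, square-integrable random couplings on $\mathbb Z^2$. Then the quenched pressure $\Pi=\lim_{L}\mathbb E\,\Pi_{[-L,L]^2}$ is continuously differentiable on $(0,\infty)$, and
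\[
\Pi'(\beta+\delta)-\Pi'(\beta)=O\big(\delta\log(1/\delta)\big)\qquad\text{as }\delta\downarrow0,
\]
locally uniformly in $\beta$. In particular $\alpha\le0$. The same holds for every pointwise limit of pressures of planar Ising ferromagnets along which $M$ stays bounded.
\end{corollary}

The corollary covers bond and site dilution, correlated disorder, Penrose tilings, Delaunay triangulations and quenched random planar maps. Besides positive powers of $|\beta-\beta_c|^{-1}$, it excludes every power of the logarithm greater than one.

\begin{remark}
The logarithms cannot be removed. Theorems~\ref{thm:bubble} and~\ref{thm:main}(i) pass to infinite-volume free states. On the critical square lattice $K(e,f)\asymp|e-f|^{-2}$, see~\cite{Hecht}, so both are attained up to the constant. Onsager's formula attains~(iii).
\end{remark}

\begin{remark}
By (ii) and the Cauchy--Schwarz inequality, the probability of any event has $\beta$-derivative $O(\sqrt{n\log n})$. Hence, in every single environment with bounded $M$, the critical window of an $L\times L$ box has width at least of order $(L\sqrt{\log L})^{-1}$.
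\end{remark}

Section~\ref{sec:prelim} expresses $K$ through a Green function and constructs the surface. Section~\ref{sec:proof} bounds its area and proves the statements above. Section~\ref{sec:discussion} lists open questions.

\section{Preliminaries}\label{sec:prelim}

In this section $G$ is a simple triangulation of the sphere.

\subsection{The propagation equation and its Green function}
We use the network form~\cite{CF,MC} of the propagation equation for Ising fermions; see also~\cite{Chelkak}. This material is classical, but we include a proof because the signs matter.

Let $\Lambda$ be the bipartite graph whose vertices are the vertices of $G$, called \emph{primal}, and the faces of $G$, called \emph{dual}. Its edges are the incident pairs and are called \emph{corners}. Each $x\in E$ is a diagonal of a quadrilateral face of $\Lambda$, which we call the \emph{quad} $x$. Label its vertices counterclockwise by $v_0,v_1,v_2,v_3,v_4=v_0$, with $v_0$ primal, and its sides by $c_j=v_{j-1}v_j$. Every corner is an odd side of one quad and an even side of another.

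Put $\theta_x:=2\arctan e^{-2J_x}$ and $w_x:=\sin\theta_x\cos\theta_x$. Then $\cos\theta_x=\tanh2J_x$ and $d\theta_x/dJ_x=-2\sin\theta_x$. Let $n(\gamma):=(\cos\gamma,\sin\gamma)$, and in the quad $x$ let
\[
(\gamma_1,\dots,\gamma_5):=(0,\ \theta_x,\ \tfrac\pi2,\ \tfrac\pi2+\theta_x,\ \pi),\qquad n_j:=n(\gamma_j).
\]
Both $(n_1,n_3)$ and $(n_2,n_4)$ are orthonormal bases, so
\begin{equation}\label{eq:closing}
\textstyle\sum_{j=1}^4(-1)^{j+1}\,n_j\otimes n_j=0 .
\end{equation}

A \emph{field} is a collection $Y=(Y_x)_{x\in E}$ of vectors in $\R^2$. Its \emph{value} on the side $c_j$ of $x$ is $\langle Y_x,n_j\rangle$. Thus $Y$ has an odd and an even value at each corner, and the odd values are simply the coordinates of $Y$. Choose signs $\varsigma_c=\pm1$ such that
\begin{equation}\label{eq:signs}
\textstyle(-1)^{\#\{x\,:\,v_0(x)=v\}}\prod_{c\ni v}\varsigma_c=-1\qquad\text{for each vertex $v$ of $\Lambda$.}
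\end{equation}
This is possible because $\Lambda$ is connected and has $|E|+2$ vertices. Let $UY$ be the field whose odd value at each corner $c$ is $\varsigma_c$ times the even value of $Y$ at $c$. The matrix $U$ is orthogonal. We call $Y$ \emph{regular} at $c$ if $(Y-UY)(c)=0$. If two fields are regular at $c$, then the product and the ratio of their values are the same on both sides of $c$.

\begin{proposition}\label{prop:green}
The matrix $\Id-U$ is invertible for all $\theta\in[0,\frac\pi2]^E$. Let $\cG_{xe}$ denote the $2\times2$ blocks of the skew-symmetric matrix $\cG:=2(\Id-U)^{-1}-\Id$, and put $\kappa(x,e):=-\det\cG_{xe}$. For $x\ne e$,
\begin{equation}\label{eq:cov}
K(x,e)=w_xw_e\,\kappa(x,e)\qquad\text{and}\qquad\kappa(x,e)=\kappa(e,x)\ge0 .
\end{equation}
For a dense set of $\theta$, no entry of $(\Id-U)^{-1}$ vanishes.
\end{proposition}

\begin{proof}
Expand $Q:=\det(\Id-U)$ over families of disjoint cycles. A step of a cycle crosses a quad from an odd side to an even side; draw it as a small arc around their common vertex. The corresponding entry of $U$ is $\varsigma_c\cos\theta_x$ or $\varsigma_c\sin\theta_x$, with an extra minus sign exactly when this vertex is $v_0$. Each cycle is then a Jordan curve, and the primal ends of the corners it crosses lie on one side of it, which we call the inside.

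Let $S$ be the set of vertices of $\Lambda$ lying inside, and let $q$ be the number of quads whose centres lie inside. The corresponding vertices, faces and edges of $G$ form a contractible complex, so $|S|-q=1$. Multiply~\eqref{eq:signs} over $v\in S$. Only the signs $\varsigma_c$ of crossed corners survive. If the centre of a quad is outside, its vertices in $S$ are exactly those around which the cycle turns. If the centre is inside, they are the complementary ones, which costs a factor $-1$. Hence the cycle has sign $(-1)^{|S|-q}=-1$. All terms of the expansion are therefore non-negative, and $Q\ge1$.

Let $R$ be the rotation by $\frac\pi2$. Let $R_x$ act as $R$ on the block $x$ and as $0$ on the other blocks, and write $\cG_{xx}=g_xR$. With $\partial_x=\partial/\partial\theta_x$ we have $\partial_xU=-UR_x$. This gives
\[
\partial_x\log Q=-g_x,\qquad \partial_x\cG=-\tfrac12(\cG-\Id)R_x(\cG+\Id).
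\]
Since $BRB^\top=(\det B)R$ for every $2\times2$ matrix $B$, we obtain
\begin{equation}\label{eq:dg}
\partial_xg_x=\tfrac12(1+g_x^2),\qquad \partial_eg_x=\tfrac12\det\cG_{xe}\quad(e\ne x).
\end{equation}
The first identity means that $\partial_x^2\sqrt Q=-\frac14\sqrt Q$. The same equations hold for
\[
P\ :=\ \sum_\sigma\ \prod_{x:\,\eps_x=1}\cos\tfrac{\theta_x}2\prod_{x:\,\eps_x=-1}\sin\tfrac{\theta_x}2\ =\ \cZ_G(J)\prod_x e^{-J_x}\cos\tfrac{\theta_x}2 .
\]
A solution of these equations is determined by its values on $\{0,\frac\pi2\}^E$. At such a point let $\omega:=\{x:\theta_x=0\}$, and let $k$ be the number of components of $(V,\omega)$. Then $P=2^{k-(|E|-|\omega|)/2}$. The matrix $U$ is a signed permutation whose cycles are the $2k+|\omega|-|V|$ loops separating $\omega$ from its dual, and each cycle contributes a factor $2$ to $Q$. Therefore $Q=2^{|E|-|V|}P^2$ identically. By~\eqref{eq:dg},
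\[
\Cov(\eps_x,\eps_e)=4\sin\theta_x\sin\theta_e\,\partial_x\partial_e\log P=\sin\theta_x\sin\theta_e\,\kappa(x,e).
\]
Together with Griffiths' inequality this gives~\eqref{eq:cov}.

If $\omega$ is a spanning tree, then $U$ is a single cycle of sign $-1$, and all entries of $(\Id-U)^{-1}$ equal $\pm\frac12$. The last claim follows by analyticity.
\end{proof}

For $a\in\R^2$, let $Y^{e,a}$ be the result of applying $2(\Id-U)^{-1}$ to the field that equals $a$ at $e$ and vanishes elsewhere. Then
\[
Y^{e,a}_x=\cG_{xe}a\quad(x\ne e),\qquad Y^{e,a}_e=a+g_eRa .
\]
This field is regular except at those odd sides $c_j$ of $e$ for which $\langle a,n_j\rangle\ne0$.

\subsection{Darts and Lorentz-minimal quadrilaterals}\label{sub:darts}
Fix one quad, with $\theta\in(0,\frac\pi2)$ and $w=\sin\theta\cos\theta$. Let $\xi\in\R^2$ be such that all $\xi_j:=\langle\xi,n_j\rangle$ are non-zero. Define points in the plane by
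\[
p_0:=0,\qquad p_j-p_{j-1}:=(-1)^{j+1}\xi_jn_j .
\]
Then $p_4=p_0$ by~\eqref{eq:closing}. We call the filled quadrilateral $D=p_1p_2p_3p_4$ a \emph{dart}. Darts are the faces of the S-graphs of~\cite{Chelkak}, which are an Ising version of the T-graphs of Kenyon and Sheffield~\cite{KS}. For a function $F$ on $D$ put
\[
\ell[F]\ :=\ \sum_{j=1}^4\frac{\sin(\gamma_{j+1}-\gamma_j)}{\xi_j\xi_{j+1}}\,F(p_j).
\]

\begin{lemma}\label{lem:dart}
{\rm(i)} For $\xi'\in\R^2$ and $\xi_j':=\langle\xi',n_j\rangle$,
\begin{equation}\label{eq:ell}
\det(\xi,\xi')\,\ell[F]=-\textstyle\sum_{j=1}^4(\xi'_j/\xi_j)\,\big(F(p_j)-F(p_{j-1})\big).
\end{equation}
{\rm(ii)} The functional $\ell$ vanishes on affine functions, and $\ell[\langle q,\cdot\rangle^2]=w|q|^2$ for $q\in\R^2$.

\noindent {\rm(iii)} The dart is a simple, clockwise oriented quadrilateral of area $\frac12w|\xi|^2$. There is exactly one $j$ with $\xi_j\xi_{j+1}<0$, and the angle at this $p_j$ exceeds $\pi$. We call it the \emph{reflex vertex}.
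\end{lemma}

\begin{proof}
We have $\xi'_{j+1}/\xi_{j+1}-\xi'_j/\xi_j=\det(\xi,\xi')\sin(\gamma_{j+1}-\gamma_j)/(\xi_j\xi_{j+1})$, so summation by parts gives (i). For affine $F$ the right-hand side of~\eqref{eq:ell} vanishes by~\eqref{eq:closing}.

Next, $\xi_1=\xi_2\cos\theta-\xi_4\sin\theta$ and $\xi_3=\xi_2\sin\theta+\xi_4\cos\theta$. Hence
\[
p_1=(\xi_1,0),\qquad p_2=-\sin\theta\cdot(\xi_4,\xi_2),\qquad p_3=\xi_4\,(-\sin\theta,\cos\theta).
\]
Substituting these points shows that $\ell[p\otimes p]=w\,\Id$, which proves (ii).

The function $\langle\xi,n(\gamma)\rangle$ changes sign exactly once on $[0,\pi]$, so $\ell$ has one negative and three positive coefficients. By (ii), the corresponding vertex is a strict convex combination of the other three, and these are not collinear. At each of the other three vertices the boundary turns right, since the determinant of the two adjacent sides is $-\xi_j\xi_{j+1}\sin(\gamma_{j+1}-\gamma_j)$. Finally, the diagonals $p_2-p_0$ and $p_3-p_1=\cos\theta\cdot(-\xi_2,\xi_4)$ are orthogonal and have lengths $|\xi|\sin\theta$ and $|\xi|\cos\theta$.
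\end{proof}

The next lemma gives the dart a conformal structure. We write $\HH$ for the upper half-plane.

\begin{lemma}\label{lem:fill}
There is a harmonic map $p:\HH\to D$ such that, for every $F\in C^2(D)$,
\begin{equation}\label{eq:fill}
\int_\HH\Delta(F\circ p)\,\Im z\,d^2z=\ell[F],\qquad\text{and}\qquad\int_\HH|\Jac p|\,\Im z\,d^2z\ \ge\ \frac{w^2}5\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi^\perp:=R\xi/|\xi|^2$, so that $\det(\xi,\xi^\perp)=1$. Put
\[
z(\gamma):=\langle\xi^\perp,n(\gamma)\rangle/\langle\xi,n(\gamma)\rangle,\qquad z_j:=z(\gamma_j).
\]
Then $\ell[F]=\sum_j(z_{j+1}-z_j)F(p_j)$. Let $r$ be the reflex vertex and define
\[
p(z)\ :=\ r-\pi^{-1}\textstyle\sum_{j=1}^4(p_j-p_{j-1})\arg(z-z_j).
\]
This map equals $p_j$ on the arc of $\R\cup\{\infty\}$ going from $z_j$ to $z_{j+1}$.

Let $\nu(z)\in\mathbb C^2$ be the affine function with $\langle\xi,\nu\rangle=1$ and $\langle\xi^\perp,\nu\rangle=z$, where the pairing is bilinear. With $\mu_j:=(-1)^{j+1}\xi_j^2$ we have $p_j-p_{j-1}=\mu_j\nu(z_j)$, and~\eqref{eq:closing} says that $\sum_j\mu_jz_j^k=0$ for $k=0,1,2$. It follows that
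\begin{equation}\label{eq:weier}
dp=\Im\big[\nu(z)\,\varpi(z)\,dz\big],\qquad \varpi(z):=-\frac1\pi\sum_j\frac{\mu_j}{z-z_j}=\frac{\mathrm{const}}{\prod_j(z-z_j)}\,.
\end{equation}
In particular $|\Jac p|=|\varpi|^2\Im z>0$. Thus $p(\HH)$ is a bounded open set whose boundary lies in the cluster set of $p$, which is $\partial D$. Hence $p(\HH)\subset D$.

Let $u:=F\circ p-F(r)$ and $\bar u(y):=\int_\R u(x+iy)\,dx$. At infinity $u=O(|z|^{-2})$ and $\nabla u=O(|z|^{-3})$, while $\nabla p=O(|z-z_j|^{-1})$ near $z_j$. Also $\Delta u=O(|\nabla p|^2)$, so the first integral in~\eqref{eq:fill} converges absolutely. Since $\bar u'(y)=O(\log\frac1y)$ as $y\to0$, this integral equals $\int_0^\infty y\,\bar u''(y)\,dy=\bar u(0+)=\ell[F]$.

For the second integral we use the coordinate $\gamma$ in the half-strip $0\le\Re\gamma<\pi$, $\Im\gamma>0$. We have
\[
\Im z=\frac{\sinh(2\Im\gamma)}{2\,|\langle\xi,n(\gamma)\rangle|^2}\,,\qquad
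\varpi\,dz=\frac{4w}{\pi}\cdot\frac{\langle\xi,n(\gamma)\rangle^2\,d\gamma}{\sin2\gamma\,\sin2(\gamma-\theta)}\,.
\]
The second formula follows from $z-z_j=\sin(\gamma-\gamma_j)/(\xi_j\langle\xi,n(\gamma)\rangle)$, and its constant is fixed by the residue at $\gamma=0$. Both sines in its denominator are at most $\cosh(2\Im\gamma)$ in modulus. Therefore
\[
\int_\HH|\varpi|^2(\Im z)^2\,d^2z\ \ge\ \frac{4w^2}{\pi}\int_0^\infty\frac{\sinh^22y}{\cosh^42y}\,dy\ =\ \frac{2w^2}{3\pi}\ \ge\ \frac{w^2}5\,.\qedhere
\]
\end{proof}

\begin{remark}
Since $\det(\nu\otimes\nu)=0$, the formula $\Im\int\nu\otimes\nu\,\varpi\,dz$ is a conformal harmonic parametrization of a surface in the space $\R^{2,1}$ of symmetric matrices. This is the Lorentz-minimal surface spanning the light-like quadrilateral~\eqref{eq:closing}; it corresponds to the case of an outer face of degree four in~\cite{CLR2}. Applying these matrices to $\xi$ gives the map $p$. Harmonic maps of this kind onto polygons were studied by Sheil-Small~\cite{SS}.
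\end{remark}

\subsection{The sphere of darts and the maximum principle}\label{sub:sphere}
Assume that $\theta\in(0,\frac\pi2)^E$ and that no entry of $(\Id-U)^{-1}$ vanishes. Fix $f\in E$ and $b\in\{n_1,n_3\}$, and let $c_*$ be the corresponding side of $f$. The field $X:=Y^{f,b}$ has no zero values and is regular except at $c_*$, where $X(c_*)=1$ and $(UX)(c_*)=-1$.

Let $D_x$ and $\ell_x$ be the dart and the functional built from $\theta_x$ and $\xi=X_x$. Identify the quad $x$ with $D_x$ by $v_j\mapsto p_j$, and glue the darts affinely along the corners. We obtain an oriented piecewise affine sphere $\Sigma$, in which each dart is cut into two triangles by its inner diagonal.

A field $Y$ defines the constant one-form $\langle Y_x,dp\rangle$ on each dart. Its integral along a side, from the primal end to the dual end, is the product of the values of $X$ and $Y$ on that side. So the forms on two adjacent darts agree along every corner at which $X$ and $Y$ are regular. For $Y=X$ they also agree along $c_*$. Hence
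\[
dh:=\langle X_x,dp\rangle
\]
defines a continuous function $h$ on $\Sigma$, which is affine and non-constant on each dart. This is Smirnov's primitive of $X^2$, see~\cite{Smirnov}. We normalize it to equal $0$ and $1$ at the two ends of $c_*$.

Let $v$ be a vertex of $\Lambda$ that is not an end of $c_*$. Over the quads containing $v$, multiply the quantities $\xi_j\xi_{j+1}$ attached to $v$. By~\eqref{eq:signs} the product is negative. Therefore
\begin{equation}\label{eq:reflex}
\text{each vertex outside $c_*$ is the reflex vertex of at least one dart.}
\end{equation}

\begin{lemma}[maximum principle]\label{lem:max}
Let $\Omega\subsetneq\Sigma$ be open and non-empty. Let $F$ be continuous on $\overline\Omega$ and locally affine on the intersection of $\Omega$ with each triangle. Suppose that each vertex in $\Omega$ is the reflex vertex of a dart on which $F$ is affine near that vertex. Then $F$ attains its maximum and its minimum on $\partial\Omega$. The same holds on relatively compact open sets in a covering space of a subset of $\Sigma$.
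\end{lemma}

\begin{proof}
If the set of maximum points misses $\partial\Omega$, then it is a compact union of vertices, edges and triangles contained in $\Omega$. Choose a vertex in this set with the largest value of $h$. An affine function that has a local maximum at a reflex vertex is constant, so the whole corresponding dart consists of maximum points. But $h$ is larger at another vertex of that dart, which is a contradiction.
\end{proof}

Applied to $h$ on $\Sigma\setminus c_*$, the lemma gives $0\le h\le1$. The increments of $h$ along corners are the squared values of $X$, so these values are at most $1$ in modulus. Since $f$ and $b$ were arbitrary, linearity gives
\begin{equation}\label{eq:bounded}
\text{all values of $Y^{e,a}$ are at most $\sqrt2\,|a|$ in modulus.}
\end{equation}

\section{Proof of Theorems~\ref{thm:bubble} and~\ref{thm:main}}\label{sec:proof}

Adding vertices and edges with zero couplings does not change~\eqref{eq:bubble}. We may therefore assume that $G$ is a simple triangulation. After inserting a vertex of degree three into each face that contains both $e$ and $f$, we may also assume that the quads $e$ and $f$ have no common side. Both sides of~\eqref{eq:bubble} are continuous in $J$, so we may take $\theta$ as in Section~\ref{sub:sphere}.

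\subsection{Coordinates on the cylinder}
We keep the notation $X=Y^{f,b}$, $c_*$, $\Sigma$, $h$, and set
\[
X':=Y^{f,Rb},\qquad \kappa:=\kappa(e,f),\qquad\lambda:=|X_e|>0 .
\]
Let $a:=X_e/\lambda$, let $a'$ be a unit vector orthogonal to $a$, and put $Y:=Y^{e,a}$ and $Z:=Y^{e,a'}$. By Proposition~\ref{prop:green},
\begin{equation}\label{eq:dets}
\det(X_x,X'_x)=-\kappa(x,f)\ \ (x\ne f),\qquad \det(Y_x,Z_x)=\pm\kappa(x,e)\ \ (x\ne e),
\end{equation}
where the sign $\pm$ does not depend on $x$. The vectors $X_e$ and $X'_e$ have length at most $\sqrt2$, so $\kappa\le\sqrt2\lambda\le2$. By skew-symmetry of $\cG$ we have $\langle Y_f,b\rangle=-\lambda$ and $\langle Z_f,b\rangle=0$. Combined with~\eqref{eq:dets}, this gives
\begin{equation}\label{eq:small}
|Z_f|=\kappa/\lambda,\qquad |\langle X'_e,a'\rangle|=\kappa/\lambda .
\end{equation}

On the darts $D_x$ with $x\ne e$ define
\[
ds:=\langle Y_x,dp\rangle,\qquad dt:=\langle Z_x,dp\rangle .
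\]
The form $ds$ is closed outside $D_e\cup c_*$. Its primitive $s$ is multivalued and serves as the angular coordinate on the cylinder. Since $Z$ vanishes at $c_*$, the form $dt$ is closed on the whole disc $\Sigma\setminus\Int D_e$. We take its primitive $t$ that vanishes on $c_*$, and extend it affinely to each of the two triangles of $D_e$.

Let $v_e$ be the reflex vertex of $D_e$. Replacing $a'$ by $-a'$ if needed, we assume that $T:=t(v_e)\ge0$. A level $\tau$ is \emph{regular} if it is not the value of $t$ at a vertex. On $\partial D_e$, the form $ds$ and the values of $Y$ and $Z$ are always taken from the outside. By~\eqref{eq:bounded},
\begin{equation}\label{eq:hole}
\textstyle\int_{\partial D_e}|ds|\ \le\ \sqrt2\sum_{j=1}^4|\langle X_e,n_j\rangle|\ \le\ 4\lambda .
\end{equation}

\begin{lemma}\label{lem:levels}
We have $0\le t\le T\le4/(w_e\lambda^3)$. For each regular $\tau\in(0,T)$, the set $L_\tau:=\{t=\tau\}$ is a Jordan curve separating $v_e$ from $c_*$. The form $ds$ does not change sign along $L_\tau\setminus D_e$, and $\int_{L_\tau\setminus D_e}|ds|\le4\lambda$.
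\end{lemma}

\begin{proof}
By~\eqref{eq:reflex}, Lemma~\ref{lem:max} applies to $t$ on open sets that avoid $v_e$ and $c_*$. Thus $0\le t\le T$, every component of $\{t>\tau\}$ contains $v_e$, and every component of $\{t<\tau\}$ contains $c_*$. Both sets are therefore connected, so $L_\tau$ is a single Jordan curve.

By~\eqref{eq:dets} and Lemma~\ref{lem:dart}(iii), the two-form $ds\wedge dt$ does not change sign outside $D_e$. Hence $ds$ does not change sign along $L_\tau\setminus D_e$. Its integral is bounded by~\eqref{eq:hole} and Stokes' formula on $\{t\ge\tau\}\setminus\Int D_e$.

It remains to bound $T$. Formula~\eqref{eq:ell} with $\xi'=a'$, together with~\eqref{eq:bounded}, gives $\lambda|\ell_e[t]|\le4$. Since $\ell_x[h^2]=w_x|X_x|^2$, the function $F:=t+4h^2/(w_e\lambda^3)$ satisfies $\ell_x[F]\ge0$ for all $x$. Among the vertices that maximize $F$, choose one with the largest $h$. If it were the reflex vertex of a dart, then the other three vertices of that dart would also maximize $F$, and one of them would have a larger $h$. By~\eqref{eq:reflex}, it is therefore an end of $c_*$, where $F\le4/(w_e\lambda^3)$.
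\end{proof}

Pull back functions on each dart $D_x$, $x\ne e,f$, to a copy of $\HH$ by the map of Lemma~\ref{lem:fill}. From now on $\nabla$ and $\Delta$ refer to these half-planes. On their disjoint union consider the measure
\[
dm\ :=\ \kappa(x,f)\,\Im z\,d^2z .
\]
This is a version of the invariant measure of the walk on a T-graph; see~\cite{CLR1,BLR}. For an interval $I\subset\R$ define the \emph{area}
\[
\cA(I)\ :=\ \int_{\{t\in I\}}|\nabla s\wedge\nabla t|\,dm .
\]
By~\eqref{eq:fill} and~\eqref{eq:dets},
\begin{equation}\label{eq:area-lower}
\textstyle\sum_{x\ne e,f}w_x^2\,\kappa(e,x)\,\kappa(x,f)\ \le\ 5\,\cA(\R).
\end{equation}

\begin{lemma}\label{lem:energy}
{\rm(i)} Let $F$ be continuous on $\Sigma\setminus\Int D_e$ and of class $C^2$ on each dart other than $D_e$. If $F$ vanishes at the vertices of $D_e$ and $D_f$, then $\int\Delta F\,dm=0$.

\noindent {\rm(ii)} For each interval $I$ we have $\int_{\{t\in I\}}|\nabla t|^2\,dm\le C|I|\kappa/\lambda$.

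\noindent {\rm(iii)} If $\kappa>0$, then $\int|\nabla s|^2\,dm\le C/(w_f\kappa^2)$.
\end{lemma}

\begin{proof}
Let $\varphi(c)$ be the ratio of the values of $X'$ and $X$ at a corner $c$; on the sides of $f$ we take it from the outside. Sum~\eqref{eq:ell} over $x\ne e,f$, with $\xi'=X'_x$. A corner shared by two of these quads is traversed in both directions, so its contributions cancel. By~\eqref{eq:fill} and~\eqref{eq:dets}, for every $F$ with the regularity stated in (i),
\begin{equation}\label{eq:stationary}
\int\Delta F\,dm\ =\ -\oint_{\partial D_e}\varphi\,dF-\oint_{\partial D_f}\varphi\,dF,
\end{equation}
where each boundary is traversed in the order $v_0,v_1,v_2,v_3$. This proves (i).

For (ii), take $F=\phi(t)$, where $\phi$ is smooth, $\phi''\ge\mathbf 1_I$ and $|\phi'|\le|I|$. The increment of $F$ along a side is at most $|I|$ times the modulus of the product of the values of $X$ and $Z$. By~\eqref{eq:bounded} and~\eqref{eq:small}, the integral over $\partial D_f$ is at most $C|I||Z_f|=C|I|\kappa/\lambda$. In the integral over $\partial D_e$ we may subtract a constant from $\varphi$. This replaces $X'_e$ by its component orthogonal to $X_e$, which has length $\kappa/\lambda$. So the same bound holds there. Since $\Delta F=\phi''(t)|\nabla t|^2$, (ii) follows.

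For (iii), Lemma~\ref{lem:dart}(iii), the coarea formula and Lemma~\ref{lem:levels} give
\[
\tfrac12\sum_{x\ne e}w_x\,\kappa(x,e)\,|X_x|^2=\int_{\Sigma\setminus D_e}|ds\wedge dt|\ \le\ 4\lambda T\ \le\ \frac{32}{w_e\kappa^2}\,.
\]
This holds for both choices of $b$ and for any pair of quads without a common side. Add the two bounds and exchange the roles of $e$ and $f$. With the Frobenius norm, we get
\[
\textstyle\frac12\sum_{x\ne e,f}w_x\,\kappa(x,f)\,\|\cG_{xe}\|^2\ \le\ 64/(w_f\kappa^2).
\]
Finally, on $D_x$ we have $\int_\HH|\nabla s|^2\Im z\,d^2z=\frac12\ell_x[s^2]=\frac12w_x|\cG_{xe}a|^2$.
\end{proof}

\subsection{The area estimate}

\begin{proposition}\label{prop:area}
If $\kappa=0$, then $\cA(\R)=0$. Otherwise $\cA(\R)\le C\kappa\log(1/K)$, where $K:=K(e,f)=w_ew_f\kappa\le\frac12$.
\end{proposition}

The first claim follows from Lemma~\ref{lem:energy}(ii), and the area also vanishes if $T=0$. Assume from now on that $\kappa>0$ and $T>0$.

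Call the values of $t$ at the vertices of $D_e$ and $D_f$ \emph{special levels}. There are at most eight of them, and they include $0$, $T$ and $t_e:=\min_{D_e}t$. Define the non-increasing function
\[
o(\tau)\ :=\ \osc_{\{t\ge\tau\}}h .
\]
We call an open interval $I\subset(0,T)$ \emph{good} if it contains no special level and either
\[
I\subset(t_e,T),\qquad\text{or}\qquad I\subset(0,t_e)\ \text{ and }\ \inf\nolimits_Io\ \ge\ \tfrac9{10}\sup\nolimits_Io .
\]
Open subintervals of good intervals are good. The proposition is proved in two steps.

\begin{itemize}
\item \textbf{Step 1.} If $I$ is good and $I'$ is its middle half, then $\cA(I')\le C\kappa$.
\item \textbf{Step 2.} Summing these bounds over $[0,T]$ costs only a factor $C\log(1/K)$.
\end{itemize}

\begin{proof}[Proof of Step 1]
After shrinking $I=(\tau_0,\tau_1)$ slightly, we may assume that its endpoints are regular and belong to the original interval. Choose $\chi\in C_c^\infty(I)$ with $0\le\chi\le1$, $\chi=1$ on $I'$, and $|\chi'|^2+|\chi''|\le C|I|^{-2}$. We claim that for some $\zeta\in\R$,
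\begin{equation}\label{eq:cacc}
\int\chi(t)^2\,|\nabla(s-\zeta t)|^2\,dm\ \le\ C\lambda^2|I|^{-2}\,\mathcal E,\qquad\text{where}\ \ \mathcal E:=\int_{\{t\in I\}}|\nabla t|^2dm .
\end{equation}
This suffices. Indeed, $\nabla s\wedge\nabla t=\nabla(s-\zeta t)\wedge\nabla t$, so the Cauchy--Schwarz inequality and Lemma~\ref{lem:energy}(ii) give $\cA(I')\le C\lambda|I|^{-1}\mathcal E\le C\kappa$.

To prove~\eqref{eq:cacc} we construct bounded branches of $s-\zeta t$. We then use the following inequality, valid for harmonic $\psi$ and smooth $g$:
\begin{equation}\label{eq:pointwise}
\Delta(g^2\psi^2)\ \ge\ g^2|\nabla\psi|^2-\psi^2\big(16|\nabla g|^2+|\Delta(g^2)|\big).
\end{equation}

\smallskip
\noindent\emph{Case A: $\tau_0>t_e$.} The dart $D_e$ meets the disc $\{t\le\tau_0\}$, and their boundaries cross transversally. Hence each component of $\{t>\tau_0\}\setminus D_e$ is a Jordan domain, and $s$ is single-valued on it. By~\eqref{eq:hole} and Lemma~\ref{lem:levels}, the total variation of $s$ along its boundary is at most $8\lambda$. By the maximum principle we can choose the additive constant on each component so that $|s|\le8\lambda$. Apply Lemma~\ref{lem:energy}(i) to $\chi(t)^2s^2$ and use~\eqref{eq:pointwise}. This gives~\eqref{eq:cacc} with $\zeta=0$.

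\smallskip
\noindent\emph{Case B: $\tau_1<t_e$.} Now $S:=\{\tau_0\le t\le\tau_1\}$ is an annulus disjoint from $D_e$ and $c_*$. Let $H$ be the increasing affine function of $h$ whose range on $\{t\ge\tau_0\}$ is $[0,1]$. Since $I$ is good, the set $\{t\ge\tau_1\}$ contains a point where $H\ge\frac9{10}$ and a point where $H\le\frac1{10}$. By the maximum principle, every component of $\{H>\frac45\}$ or of $\{H<\frac15\}$ meets $c_*$. Hence there are two simple arcs that cross $S$ and touch $\partial S$ only at their endpoints, with $H>\frac45$ on the first and $H<\frac15$ on the second.

Pass to the universal cover of $S$, which is a strip. List the lifts of the two arcs in order as $(\Gamma_j)_{j\in\mathbb Z}$, so that $H>\frac45$ on $\Gamma_j$ for even $j$. By Lemma~\ref{lem:levels}, the function $s$ is monotone along each boundary line, and the deck transformation $\Gamma_j\mapsto\Gamma_{j+2}$ changes it by at most $4\lambda$. Choose $\zeta$ and a constant so that
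\[
\psi\ :=\ s-\zeta t-\mathrm{const}
\]
vanishes at both ends of $\Gamma_0$. Then $|\psi|\le4\lambda$ on both boundary lines between $\Gamma_{-2}$ and $\Gamma_2$.

Let $B:=\max_{\Gamma_0\cup\Gamma_1}|\psi|$. Then $|\psi|\le B+4\lambda$ on $\Gamma_{-1}\cup\Gamma_2$. The inequalities
\[
\pm\psi\ \le\ 4\lambda+\tfrac54(B+4\lambda)(1-H)
\]
hold on the boundary of the region between $\Gamma_{-1}$ and $\Gamma_1$, and therefore also inside it. On $\Gamma_0$ they give $|\psi|\le4\lambda+\frac14(B+4\lambda)$. The same argument between $\Gamma_0$ and $\Gamma_2$, with $H$ in place of $1-H$, gives this bound on $\Gamma_1$. It follows that $B\le7\lambda$. By the maximum principle again, $|\psi|\le11\lambda$ everywhere between $\Gamma_{-1}$ and $\Gamma_2$.

We thus have two branches of $\psi$ that are bounded by $11\lambda$. The branch $\psi_+$ is defined on $S$ minus the second arc, and $\psi_-$ on $S$ minus the first arc. Fix smooth functions $\eta_\pm$ on $[0,1]$ with $\eta_+^2+\eta_-^2=1$, $\eta_+=0$ on $[0,\frac13]$ and $\eta_-=0$ on $[\frac23,1]$. Put $g_\pm:=\chi(t)\eta_\pm(H)$. The function $g_+^2\psi_+^2+g_-^2\psi_-^2$, extended by zero, satisfies the assumptions of Lemma~\ref{lem:energy}(i). Therefore~\eqref{eq:pointwise} gives
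\[
\int\chi(t)^2|\nabla\psi|^2dm\ \le\ C\lambda^2\Big(|I|^{-2}\mathcal E+\int\chi(t)^2|\nabla H|^2dm\Big).
\]
The same lemma and inequality, applied to $\chi(t)^2H^2$, bound the last integral by $C|I|^{-2}\mathcal E$. This proves~\eqref{eq:cacc}.
\end{proof}

\begin{proof}[Proof of Step 2]
Put $\delta:=K^4$. By Lemma~\ref{lem:energy}(ii),(iii) and $\kappa\le\sqrt2\lambda$, every interval $I$ of length at most $\delta$ satisfies
\[
\cA(I)^2\ \le\ C\delta/(w_f\kappa^2)\ \le\ C\kappa^2 .
\]
Let $I$ be good. Its points at distance at least $r>0$ from both endpoints are covered by the middle halves of at most $C(1+\log_+(|I|/r))$ subintervals of $I$. Combining this with Step~1, we see that if an interval $I_0\subset\overline I$ lies at distance at least $d\ge0$ from both endpoints of $I$, then
\begin{equation}\label{eq:whitney}
\cA(I_0)\ \le\ C\kappa\Big(1+\log_+\frac{|I|}{\max(d,\delta)}\Big).
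\end{equation}
Lemma~\ref{lem:levels} gives $T\le CK^{-3}$. Taking $d=0$ in~\eqref{eq:whitney}, we obtain
\begin{equation}\label{eq:one-good}
\cA(\overline I)\ \le\ C\kappa\log(1/K)\qquad\text{for every good interval $I$.}
\end{equation}

The special levels cut $(0,T)$ into at most seven intervals. Those above $t_e$ are good, so~\eqref{eq:one-good} applies to them. Let $I_*$ be one of the intervals below $t_e$. On $I_*$ we have
\[
1\ \ge\ o(\tau)\ \ge\ \osc_{D_e}h\ \ge\ \lambda^2/2\ \ge\ \kappa^2/4 .
\]
Moreover, $o$ is \emph{convex} on $I_*$. Indeed, the maximum principle gives $\max_{\{t\ge\tau\}}h=\max_{\{t=\tau\}}h$. Applied to $h$ minus an affine function of $t$ on the set $\{\tau_0<t<\tau_1\}$, it shows that this maximum is convex in $\tau$. The same holds for $-h$.

Let $\rho:=(9/10)^{1/3}$ and
\[
I_j:=\{\tau\in I_*:\ \rho^{j+1}<o(\tau)\le\rho^j\},\qquad d_j:=|I_j| .
\]
The non-empty $I_j$ are consecutive intervals, indexed by $j_0\le j\le j_1$, where $0\le j_0\le j_1\le C\log(1/K)$. The interior of a union of three consecutive ones is good. We bound the areas of the first two and the last two by~\eqref{eq:one-good}.

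Now let $j_0+2\le j\le j_1-2$. For $k=j-1,j,j+1$, the function $o$ drops by exactly $\rho^k(1-\rho)$ across $I_k$. By convexity,
\[
d_j\ge\rho\,d_{j-1}\qquad\text{and}\qquad d_{j+1}\ge\rho\,d_j .
\]
Let $I$ be the interior of the union of $I_{j-1}$, $I_j$ and the initial part of $I_{j+1}$ of length $\rho d_j$. Then $I$ is good, $|I|\le4d_j$, and $I_j$ lies at distance at least $\rho^2d_{j-1}$ from the endpoints of $I$. Put $\hat d_j:=\max(d_j,\delta)$. Since $\hat d_j\ge\rho\hat d_{j-1}$, the estimate~\eqref{eq:whitney} gives
\[
\cA(I_j)\ \le\ C\kappa\big(1+\log\hat d_j-\log\hat d_{j-1}\big).
\]
The sum over $j$ telescopes, and is at most $C\kappa\,(j_1+\log_+(T/\delta))\le C\kappa\log(1/K)$. This proves Proposition~\ref{prop:area}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bubble}]
By~\eqref{eq:cov} and~\eqref{eq:area-lower}, the terms with $x\ne e,f$ add up to at most $5w_ew_f\cA(\R)$, and we apply Proposition~\ref{prop:area}. The terms with $x=e$ and $x=f$ are each at most $K(e,f)$.
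\end{proof}

\subsection{From the area to the specific heat}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) Let $B$ be the restriction of the matrix~\eqref{eq:K} to $A\times A$, and let $N:=|A|$. We must show that its operator norm is at most $C\log(2N)$. For $y\ge0$ we have $y\log(2/y)\le y\log(2N)+1/N$. Theorem~\ref{thm:bubble} therefore gives
\[
B^2(e,f)\ \le\ C\log(2N)\,B(e,f)+C/N\qquad(e\ne f).
\]
Since $B$ is positive semidefinite, we also have $B^2(e,e)\le\|B\|\,B(e,e)\le\|B\|$. By the Perron--Frobenius theorem there is a unit vector $v$ with non-negative entries and $Bv=\|B\|v$. Thus
\[
\|B\|^2=\langle v,B^2v\rangle\ \le\ \|B\|+C\log(2N)\,\|B\|+C,
\]
which gives the claim.

(ii) We have $n\Pi_G''(\beta)=\Var(\sum_eJ_e\eps_e)$, where the variance is taken at the couplings $\beta J$. Apply (i) with $u_e=J_e/\tanh(2\beta J_e)$, and with $u_e=0$ if $J_e=0$. It remains to note that $u_e\le J_e+(2\beta)^{-1}$ and $|E|\le3n$.

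(iii) We use the following consequence~\cite[Lemma~1]{Fred} of the planar separator theorem~\cite{LT}. For every integer $r\ge2$, the edges of a simple planar graph with $n$ vertices can be partitioned into subgraphs with at most $r$ vertices each, in such a way that
\[
q:=\textstyle\sum_v\big(\#\{\text{subgraphs containing }v\}-1\big)_+\ \le\ Cn/\sqrt r .
\]
Let $\widetilde G$ be the disjoint union of these subgraphs and the isolated vertices of $G$. The ratio $\cZ_G/\cZ_{\widetilde G}$ is the probability, in the model on $\widetilde G$, that $q$ given pairs of spins agree. Expand the product of the $q$ factors $\frac12(1+\sigma\sigma')$ and use Griffiths' first inequality. This shows that the probability is at least $2^{-q}$. Hence $\widetilde\Pi(\beta):=n^{-1}\log\cZ_{\widetilde G}(\beta J)$ satisfies $|\Pi_G-\widetilde\Pi|\le C/\sqrt r$ at all temperatures.

Applying (ii) to each subgraph gives $\widetilde\Pi''\le C(M+\beta^{-2})\log r$ on $[\beta/2,\infty)$. Take $r=\lceil\delta^{-4}\rceil$ and $\beta_*:=\beta+\delta/2$. Then
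\[
\Pi_G(\beta_*+\delta)+\Pi_G(\beta_*-\delta)-2\Pi_G(\beta_*)\ \le\ C(1+M+\beta^{-2})\,\delta^2\log(1/\delta).
\]
By convexity, the left-hand side is at least $\frac\delta2\big(\Pi_G'(\beta+\delta)-\Pi_G'(\beta)\big)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:harris}]
Deleting an edge $e$ changes $\log\cZ_G(\beta J)$ by at most $\beta J_e$, so the quenched pressure exists by the usual subdivision into boxes. The bound in Theorem~\ref{thm:main}(iii) is affine in $M$ and can therefore be averaged over the couplings. In both settings of the corollary we then have convex functions that converge pointwise and whose derivatives share a local modulus of continuity $O(\delta\log(1/\delta))$. The derivatives converge locally uniformly, and their limit has the same modulus.
\end{proof}

\section{Discussion and open questions}\label{sec:discussion}

The proof uses three properties of the model. The free-fermion structure turns the covariance into a $2\times2$ determinant. Ferromagnetism gives all these determinants the same sign, so that $m$ is a positive measure and $s$ is monotone along the level lines of $t$. Planarity makes these level lines Jordan curves and lets two arcs trap a branch of $s$. No analogue can hold for all planar Potts models, since their transition is of first order when the number of states is large.

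Our bounds hold in every environment, including the homogeneous one. For this reason they do not show that disorder makes the singularity strictly weaker than Onsager's.

\begin{oquestion}
For independent, identically distributed, non-constant couplings on $\mathbb Z^2$, can the logarithm in Corollary~\ref{cor:harris} be replaced by the double logarithm predicted in~\cite{DD}?
\end{oquestion}

One possible source of such a gain is the Cauchy--Schwarz inequality in Step~1. It is far from an equality when the tangent planes of the surface fluctuate on many scales.

Strong couplings enter Theorem~\ref{thm:main}(ii) through $M$. This dependence comes from the weight $w^2$ in Lemma~\ref{lem:fill}, and we do not know whether it is needed.

\begin{oquestion}
Is the specific heat of every Ising ferromagnet on a simple planar graph with $n$ vertices at most $C\log n$, with no condition on the couplings? If so, which graphs attain the best constant as $n\to\infty$?
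\end{oquestion}

\end{document}
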